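\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\renewcommand{\O}{\mathcal O}
\newcommand{\XX}{\mathbb X}
\newcommand{\PP}{\mathbb P}
\newcommand{\sO}{\mathscr O}
\newcommand{\sL}{\mathscr L}
\newcommand{\sE}{\mathscr E}
\newcommand{\sF}{\mathscr F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\bH}{\mathbf H}
\newcommand{\bM}{\mathbf M}
\newcommand{\sT}{\mathsf T}
\newcommand{\sB}{\mathsf B}
\newcommand{\rhobar}{\overline\rho}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cone}{cone}
\newcommand{\id}{\mathrm{id}}
\newcommand{\iHom}{\underline{\Hom}}
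\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{fact}[lem]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{example}[lem]{Example}
\newtheorem{remark}[lem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Deformations of Fixed Inertial Type]{$G$-Valued Deformation Rings of Fixed Inertial Type are Cohen--Macaulay when $\ell\neq p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the lifting rings of fixed inertial type of any mod $p$ representation of the Galois group of an $\ell$-adic field are Cohen--Macaulay, for every odd $p\neq\ell$ and every possibly disconnected reductive group. The same holds for arbitrary unions and intersections of types, and for $p=2$ outside one explicit family of cases. The main idea is to realize the ring of functions on tame parameters as a summand of a Cohen--Macaulay module which has finite flat dimension over a self-injective order built from Soergel bimodules.
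\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Fix primes $\ell\neq p$, a finite extension $L/\mathbf Q_\ell$ with residue field of size $q$, and a $p$-adic field $K$ with ring of integers $\O$, uniformizer $\varpi$ and residue field $k$. Let $G$ be a smooth affine $\O$-group with reductive identity component and finite component group. A continuous representation $\rhobar:\Gamma_L\to G(k)$ has a universal lifting ring $R^\square$, and lifting and modularity theorems depend on finding quotients of $R^\square$ with good commutative algebra. The minimally ramified quotient is formally smooth. It was constructed for $\mathrm{GL}_n$ in \cite{CHT}, for symplectic and orthogonal groups by Booher \cite{Boo}, and for general groups under conditions on $p$ in \cite{BCT}. However, it sees only one inertial type. Congruences which change the level involve the other types, whose rings are often singular.

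Recall that a lift in characteristic zero has a Weil--Deligne representation $(r,N)$, and that its \emph{inertial type} is the $G^\circ(\overline K)$-conjugacy class of $r|_{I_L}$. The ring $R^\square[1/p]$ is reduced of dimension $\dim G_k$, and after enlarging $K$ the type is constant on each of its connected components \cite{BG,BPa}. So a set $\Sigma$ of types defines an idempotent $e_\Sigma\in R^\square[1/p]$, and
\[
R^\Sigma:=e_\Sigma R^\square
\]
is the reduced $\O$-flat quotient of $R^\square$ whose $\overline K$-points are the lifts with type in $\Sigma$. Our main result is the following.

\begin{thm}\label{thm:main}
Suppose $p$ is odd, and let $G$ and $\rhobar$ be arbitrary.
\begin{enumerate}
\item For every set $\Sigma$ of inertial types, $R^\Sigma$ is zero or Cohen--Macaulay.
\item If $\xi_1,\dots,\xi_n$ are $n\geq2$ distinct types of lifts of $\rhobar$, then $R^{\xi_1}\otimes_{R^\square}\dots\otimes_{R^\square}R^{\xi_n}$ is Cohen--Macaulay of dimension $\dim G_k$. In particular, some irreducible component of $\Spec R^\square/\varpi$ lies in every non-empty $\Spec R^\xi$.
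\end{enumerate}
For $p=2$ the same holds under the hypothesis $(*)$ of \S\ref{sec:general}, for example if $G$ is connected and $\rhobar$ is tame.
\end{thm}

There is no condition on $q$ modulo $p$, and $p$ may be bad for $G$. The theorem covers $L$-groups and lifts with fixed similitude character (Remark~\ref{rmk:multiplier}). The case we leave open is that $p=2$ and inertia acts by an outer automorphism on a factor of type $A_{2n}$ of a certain centralizer.

The Cohen--Macaulay property is what controls torsion in global deformation rings. If a local ring which is finite over $\O$ is presented as a quotient of an $\O$-flat Cohen--Macaulay ring of dimension $d+1$ by $d$ elements, then it is $\O$-flat. In the same way, this property lets the Taylor--Wiles--Kisin method prove $R=\mathbf T$ rather than $R[1/p]=\mathbf T[1/p]$; see \cite{Sno}.

The unrestricted space of parameters is a flat local complete intersection \cite{DHKM}. For $\mathrm{GL}_2$, Shotton \cite{Sho} proved that the fixed-type rings are Cohen--Macaulay by finding their equations. Funck and Shotton \cite{FS} treated the related Steinberg component for $\mathrm{GL}_3$ when $p>3$ and $q\equiv1\pmod p$. The difficulty in general is that $R^\Sigma$ is defined by a Zariski closure, and a union of components of $\Spec R^\square$ need not be Cohen--Macaulay.

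\begin{example}
Take $G=\mathrm{GL}_4$, and let $\rhobar$ be unramified with distinct Frobenius eigenvalues $a,qa,b,qb$, no further ratio of which is $q$. Then $R^\square$ is a power series ring over $\O[[x_1,x_2,n_1,n_2]]/(x_1n_1,x_2n_2)$. The closure of the locus where $N$ has rank one is $V(x_1,n_2)\cup V(x_2,n_1)$, which is not Cohen--Macaulay. Thus Theorem~\ref{thm:main} becomes false if the orbit of $N$ is made part of the type.
\end{example}

We now sketch the proof. A standard reduction replaces $R^\square$ by a local ring of a scheme $X$ of tame parameters for a smaller group $H$. The type is recorded by a map from $X$ to the spectrum of a finite $\O$-algebra $E$. We construct an $\O$-order $\Lambda$ receiving a map from $E$, and a module $\Pi$ over $\Lambda\otimes\O[X]$, such that:
\begin{itemize}
\item $\Pi$ is maximal Cohen--Macaulay over $\O[X]$, and has $\O[X]$ as a summand;
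\item $\Lambda$ is isomorphic to its $\O$-dual as a module over itself;
\item $\Pi$ has finite flat dimension over $\Lambda$.
\end{itemize}
Together these force the completion of $\Pi$ to be a \emph{constant} family $\Pi_0[[t_1,\dots,t_d]]$ of $\Lambda$-modules. Applying an idempotent of $E[1/p]$ to a constant family visibly gives a Cohen--Macaulay module.

Both $\Lambda$ and $\Pi$ are traces of Frobenius. The model for $\Lambda$ is a block of a finite reductive group, which Eteve \cite{Et1,Et2} and Zhu \cite{Zh2} describe as the trace of a Hecke category; we do not use this description. The module $\Pi$ is a relative of the coherent Springer sheaf. Zhu \cite{Zh1} conjectured that such sheaves are Cohen--Macaulay, by analogy with patched modules. With field coefficients, results of this kind were obtained by Propp \cite{Pro}, who introduced the use of traces on the noncommutative Springer resolution of \cite{BM}, and by Zhu \cite{Zh2}. Traces of Hecke categories are also used by Sempliner and Yang \cite{SY} to study the commuting scheme. Our \S\ref{sec:tilting} adapts constructions of \cite{BM,BR,MR} to twisted conjugation in a group over $\O$, and the pairing in Lemma~\ref{lem:hh} is a variant of the one in \cite{Shk}.

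\subsection{Structure of the Paper}
Section~\ref{sec:geometry} introduces $X$ and the twisted Grothendieck--Springer resolution $Y$. Section~\ref{sec:tilting} constructs tilting objects on $Y$, and \S\ref{sec:soergel} studies the action of Soergel bimodules on them. The three properties above are proved in \S\ref{sec:traces}. Sections~\ref{sec:tame} and \ref{sec:general} deduce the theorem, first for tame parameters and then in general.

\subsection{Notation and Assumptions}
The conclusions of Theorem~\ref{thm:main} descend along finite extensions of $\O$, so we enlarge $\O$ freely. Functors between derived categories are derived, and $\Hom^H$ means equivariant morphisms. For an $\O$-algebra $A$ we write $A^e=A\otimes_\O A^{\mathrm{op}}$.

In \S\S\ref{sec:geometry}--\ref{sec:tame}, $H$ is a pinned split reductive $\O$-group with a pinned automorphism $\theta$. Its torus is $T$, with character group $\XX$, and $B$ is the Borel subgroup whose roots are negative. We assume:
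\begin{enumerate}
\item[(A1)] distinct simple roots in the same $\theta$-orbit are orthogonal;
\item[(A2)] there are $\omega_\alpha\in\XX$, dual to the simple coroots, with $\theta\omega_\alpha=\omega_{\theta\alpha}$.
\end{enumerate}

\section{Tame Parameters and the Grothendieck--Springer Resolution}\label{sec:geometry}

\begin{defn}\label{defn:datum}
A \emph{tame datum} consists of $H$, pinned automorphisms $\theta$ of $p$-power order and $\sigma$ of finite order with $\sigma\theta^q\sigma^{-1}=\theta$, a central element $z\in H(\O)$, and a point $x$ as follows. Let $P=H\theta\subset H\rtimes\langle\theta\rangle$, define $\varphi:P\to P$ by $\varphi(y)=z\sigma(y^q)$, and put
\[
X=\{(g,y)\in H\times P: gyg^{-1}=\varphi(y)\}.
\]
Then $x=(\bar g,\bar y)\in X(k)$ is a point such that conjugation by $\bar y$ on $H_k$ has $p$-power order.
\end{defn}

We fix a tame datum until the end of \S\ref{sec:tame}.

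\subsection{The Resolution}
Let $W$ be the $\theta$-fixed subgroup of the Weyl group, with longest element $w_0$. Its simple reflections $s$ correspond to $\theta$-orbits of simple roots. Write $\alpha_s,\alpha_s^\vee,\omega_s$ for the sums of $\alpha,\alpha^\vee,\omega_\alpha$ over the orbit. By (A1), $W$ is the Weyl group of a root datum on the invariants $\XX^\theta$, with simple roots $\alpha_s$ and fundamental weights $\omega_s$. It also acts on the coinvariants $\XX_\theta$, where the simple roots are the images of the $\alpha$ and the simple coroots are the $\alpha_s^\vee$. For a set $J$ of simple reflections put
\[
R=\O[\XX^\theta],\qquad R^J=R^{W_J},\qquad Z=R^W,\qquad \Xi_J=R\otimes_{R^J}R.
\]
We write $\Xi_W$ when $W_J=W$. Let $\partial_s=(1-e^{-\alpha_s})^{-1}(1-e^{-\alpha_s}s)$ be the Demazure operator, and let $\partial_J$ be the composite of these along a reduced word for the longest element of $W_J$.

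Let $Q_J\supset B$ be the parabolic subgroup attached to $J$, and put $Y_J=H\times^{Q_J}Q_J\theta$. The scheme $Y=Y_\emptyset$ classifies an element of $P$ together with a Borel subgroup that it normalizes. It is smooth over $\O$ with trivial canonical bundle, and has natural maps
\[
\pi:Y\to P,\qquad \pi_s:Y\to Y_s,\qquad Y\to\Spec R.
\]
A character $\lambda$ gives an equivariant line bundle $\sL(\lambda)$ on $Y$. It depends only on the class of $\lambda$ in $\XX_\theta$, since $b\theta\mapsto\lambda(b)$ is a semi-invariant unit on $B\theta$.

\begin{fact}\label{fact:basic}
\begin{enumerate}
\item The map $\pi$ is projective and generically Galois with group $W$, compatibly with the action on $R$. The intermediate cover $Y_J$ corresponds to $W_J$.
\item Over an algebraically closed field, the elements of $B\theta$ above a given $W$-orbit in $\Spec R$ have $H$-conjugate semisimple parts, and lie in finitely many $H$-classes.
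\item The ring $Z$ is smooth over $\O$, the ring $R$ is free over $R^J$, and the pairing $\partial_J(ab)$ on $R$ is perfect over $R^J$.
\item The bimodule $\Xi_J$ is a summand of a tensor product of the $\Xi_s$ with $s\in J$.
\end{enumerate}
\end{fact}

For (1) and (2) see \cite{Spa,XZ}, and for (3) see \cite{St,HLS}. In (4), the two bimodules are the equivariant $K$-groups of a flag variety and of a Bott--Samelson resolution of it, and pushforward splits pullback.

\begin{lem}\label{lem:rankone}
Let $\alpha$ be a root in the orbit $s$, and $\omega=\omega_\alpha$. There is an equivariant $\mathbf P^1$-bundle $\PP\to Y_s$ containing $Y$ as a divisor of class $\sL(\alpha)$. The relative dualizing sheaf of $\pi_s$ is equivariantly trivial, and $\pi_{s*}\sO_Y=\sO_{Y_s}\otimes_{R^s}R$.
\end{lem}

\begin{proof}
Let $m$ be the size of the orbit, and $V$ the representation of $Q_s$ with weights $\omega$ and $\omega-\alpha$. It extends to $Q_s\rtimes\langle\theta^m\rangle$, so $y\mapsto y^m$ defines an automorphism $u$ of the associated bundle on $Y_s$. Let $\PP$ be the projectivization of this bundle. It carries line bundles $\sL(\nu)$ for $\nu\in\mathbf Z\omega+X^*(Q_s)$, and these $\nu$ represent all of $\XX_\theta$.

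By (A1), $Q_s/B=(\mathbf P^1)^m$, and $y\in Q_s\theta$ permutes the factors cyclically. So $Y$ is the scheme of $u$-stable lines, which is the zero scheme of the map $\sL(\omega-\alpha)\to\sL(\omega)$ induced by $u$. As the relative canonical bundle of $\PP$ is $\sL(-\alpha)$, the dualizing sheaf of $\pi_s$ is trivial, and $\pi_{s*}\sO_Y$ is an extension of $\sO_{Y_s}$ by $\sO_{Y_s}$.

Locally write $u=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$. On the two standard charts its eigenvalue on the stable line is $a+bt$ and $d+ct^{-1}$. The difference is $t^{-1}$ times the equation of $Y$, so it gives a \v Cech generator of the first cohomology of $\sL(-\alpha)$. Hence $1$ and the eigenvalue form a basis of $\pi_{s*}\sO_Y$. The two eigenvalues are $e^{\omega_s}$ and $e^{\omega_s-\alpha_s}$, and $R^s$ is generated by $\tr u$ and the $\theta$-invariant characters of $Q_s$. This gives the last claim.
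\end{proof}

\begin{lem}\label{lem:descent}
Let $\lambda\in\XX_\theta$ be dominant with stabilizer $W_J$, and let $M=\Gamma(Y,\sL(\lambda))$. Then $W_J$ acts on $M$, and $M=R\otimes_{R^J}M^{W_J}$. In particular $Z\subset\O[P]$ and
\[
S:=\Gamma(Y,\sO_Y)=\O[P]\otimes_ZR.
\]
\end{lem}

\begin{proof}
The bundle $\sL(\lambda)$ comes from $Y_J$, so $W_J$ acts on its rational sections. By Lemma~\ref{lem:rankone} and the projection formula, $M$ is stable under $s$ and $\partial_s$ for $s\in J$. Take bases $r_i,r_i^*$ of $R$ which are dual for the pairing of Fact~\ref{fact:basic}(3). By Galois descent every rational section $m$ is uniquely $\sum r_im_i$ with $m_i$ invariant, and then $m_i=\partial_J(r_i^*m)$. If $m\in M$, this lies in $M$. Finally $S^W=\O[P]$ because $P$ is normal.
\end{proof}

\begin{lem}\label{lem:vanishing}
If $\lambda$ is dominant, then $H^i(Y,\sL(\lambda))=0$ for $i>0$.
\end{lem}

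\begin{proof}
As $\pi$ is proper and $P$ is affine, we may work over an algebraically closed field $\kappa$. After the flat base change given by the isogeny from the product of the derived group and the central torus, we may assume that $H$ is semisimple. It is simply connected by (A2). Represent $\lambda$ by a dominant character of $T$. We must show that $\kappa[H]\otimes\lambda\otimes\kappa[B\theta]$ has no higher $B$-cohomology.

We use three results on $B$-modules. First, the $B\times B$-module $\kappa[B]$ has an increasing filtration with layers $M\otimes M'$, where $M$ is a dual Joseph module and $M'$ a minimal relative Schubert module (\cite{vdK1}; see also \cite[Theorem 11]{BPo}). Second, any such tensor product has no higher $B$-cohomology \cite{vdK1,vdK2}. Third, the class of modules filtered by dual Joseph modules is stable under tensoring with dominant characters, and with $H$-modules having a good filtration, such as $\kappa[H]$ \cite{Mat,vdK2}. Twisting by $\theta$ preserves both kinds of modules, so the lemma follows.
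\end{proof}

\subsection{Localization}
After enlarging $k$, conjugate $\bar y$ into $B\theta$, and let $\bar t$ be its image in $\Spec R$. The hypothesis on $\bar y$ makes each $e^{\alpha_s}(\bar t)$ a $p$-power root of unity in $k$, hence equal to $1$. So $W$ fixes $\bar t$. \emph{From now on we replace $Z$ by its localization at the image of $\bar t$, and we base change $R$, $P$, $Y_J$, $S$ and $X$ accordingly.} Then $R$ is local.

The map $\varphi$ lifts to $Y$ by applying $\sigma$ to the Borel subgroup. On the torus with character group $\XX^\theta$ it induces $t\mapsto z\sigma(t)^q$. This fixes $\bar t$, since $\varphi(\bar y)$ is conjugate to $\bar y$. So $\varphi$ passes to the localizations. Define
\[
E=Z/(\varphi(c)-c:c\in Z),\qquad a:H\times P\to P,\quad a(g,y)=g^{-1}\varphi(y)g.
\]
Then $X$ is an $E$-scheme.

\begin{lem}\label{lem:local}
\begin{enumerate}
\item The map $\varphi$ gives an isomorphism $Z\otimes_{\varphi,Z}R\simeq R$, which permutes the $R^J$.
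\item The map $\varphi:P\to P$ is flat, and $Y\simeq P\times_{\varphi,P}Y$.
\item The schemes $\Spec E$ and $X$ are $\O$-flat local complete intersections, and $E$ is finite over $\O$. They are Tor-independent pullbacks of the diagonals of $\Spec Z$ and $P$, along $(\id,\varphi)$ and $(\mathrm{pr}_P,a)$ respectively.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The map $t\mapsto z\sigma(t)^q$ is \'etale and normalizes $W$ together with its simple reflections. So it induces an automorphism of $\widehat R$ permuting the completions of the $R^J$. The claim may be checked after completion.

(2) Up to $\sigma$, the differential of $\varphi$ at $y$ is $\sum_{i=0}^{q-1}\mathrm{Ad}(y)^i$. Its determinant pulls back to an $H$-invariant function on $Y$, that is, to an element of $R$. The value at $\bar t$ is $q^{\dim H_k}$, so it is a unit, and $\varphi$ is a localization of an \'etale map. Hence $Y'=P\times_{\varphi,P}Y$ is regular. By (1) and Lemma~\ref{lem:descent} its ring of functions is $S$, so it is integral. The map $Y\to Y'$ is a closed immersion, and both schemes are dominant and generically finite over $P$, so it is an isomorphism.

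(3) Before localization, $\Spec E$ is covered by the schemes $\{t:z\sigma(t)^q=w(t)\}$ for $w\in W$. These are finite over $\O$, as $q\sigma-w$ is an isogeny. By Fact~\ref{fact:basic}(2), on a geometric fiber of $X$ over $\O$ the element $y$ lies in finitely many $H$-classes. The preimage of each class has dimension at most $\dim H_k$. Thus both schemes have fibers of the expected dimension. The diagonals are regular immersions, so their local equations pull back to regular sequences, also modulo $\varpi$.
\end{proof}

\section{Reflection Functors and Tilting Objects}\label{sec:tilting}

\subsection{A Filtration by Weights}
Choose a $W$-invariant inner product on $\XX_\theta\otimes\mathbf R$, and list the dominant elements $\lambda_1,\lambda_2,\dots$ of $\XX_\theta$ in order of non-decreasing length. Let $\cD_n\subset D^b(\mathrm{Coh}^HY)$ be the thick subcategory generated by the $\sL(w\lambda_i)$ with $w\in W$ and $i\leq n$. Put $\cD=\bigcup\cD_n$ and $\nabla_n=\sL(\lambda_n)$.

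\begin{lem}\label{lem:orth}
The complex $\RHom^H(\sL(\mu),\sL(\lambda))$ is $R$ if $\mu=\lambda$, and vanishes unless $\mu-\lambda$ is a sum of simple roots in $\XX_\theta$. Consequently $\nabla_n$ is right orthogonal to $\cD_{n-1}$, and $\sL(w_0\lambda_n)$ is left orthogonal to $\cD_{n-1}$.
\end{lem}

\begin{proof}
This is the $B$-cohomology of $\O[B\theta]\otimes(\lambda-\mu)$. It is computed by the $T$-invariants in the normalized cochain complex of the unipotent radical of $B$. In $\XX_\theta$, every weight of that complex is $\lambda-\mu$ plus a sum of simple roots. The sum is empty only for the functions on $T\theta$, in degree zero. This proves the first assertion. For the second, adding a non-empty sum of simple roots to a dominant element increases its length.
\end{proof}

Write $\Xi_s$ also for the functor $\pi_s^*\pi_{s*}$. By Lemma~\ref{lem:rankone} it is its own left and right adjoint. In the notation of that lemma, its kernel is the structure sheaf of the divisor $Y\times_{Y_s}Y\subset Y\times_{Y_s}\PP$. This divisor is $D+D'$, where the diagonal $D$ has class $\sL(\alpha-\omega)\boxtimes\sL(\omega)$. So $D'$ has class $\sL(\omega-\alpha)\boxtimes\sL(\alpha-\omega)$, which is trivial on $D$. Generically $D'$ is the graph of $s$.

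Let $\sT_s$ and $\sT'_s$ be the functors with kernels $\sO_{D'}$ and $\sO_{D'}(-D)$, where we push forward to the first factor. Let $\mathsf L_\lambda$ be tensoring with $\sL(\lambda)$. We obtain two exact triangles and an isomorphism
\begin{equation}\label{eq:triangles}
\id\to\Xi_s\to\sT_s,\qquad \sT_s'\to\Xi_s\to\id,\qquad \sT'_s\simeq\mathsf L_{\omega-\alpha}\sT_s\mathsf L_{-\omega}.
\end{equation}

\begin{lem}\label{lem:congruence}
The functors $\Xi_s,\sT_s,\sT'_s$ preserve each $\cD_n$ and its two orthogonals. Let $\nu\in W\lambda_n$ and $m=\langle\nu,\alpha_s^\vee\rangle$. If $m=0$, then $\sT_s$ and $\sT'_s$ fix $\sL(\nu)$. In $\cD_n/\cD_{n-1}$ we have $\sT'_s\sL(\nu)\simeq\sL(s\nu)$ if $m\geq0$, and $\sT_s\sL(\nu)\simeq\sL(s\nu)$ if $m\leq0$.
\end{lem}

\begin{proof}
Let $h(\nu)$ be the direct image of $\sL(\nu)$ under $\PP\to Y_s$, pulled back to $Y$. For $m\geq0$ it lies in degree $0$, and is filtered by line bundles of weights $\nu,\nu-\alpha,\dots,s\nu$. For $m=-1$ it vanishes. For $m\leq-2$ it lies in degree $1$, with weights $\nu+\alpha,\dots,s\nu-\alpha$. Resolving $\sO_{D'}$ gives
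\begin{align*}
\sT_s\sL(\nu)&=\cone\big(h(\nu+\omega-\alpha)\otimes\sL(\alpha-\omega)\to h(\nu)\big),\\
\sT'_s\sL(\nu)&=\cone\big(h(\nu-\alpha)\to h(\nu-\omega)\otimes\sL(\omega-\alpha)\big).
\end{align*}
Weights strictly between $\nu$ and $s\nu$ are shorter than $\nu$, so the stated isomorphisms follow. With \eqref{eq:triangles} they show that $\Xi_s$ preserves $\cD_n$. It preserves the orthogonals by self-adjointness, and \eqref{eq:triangles} then gives the same for $\sT_s$ and $\sT'_s$.
\end{proof}

\begin{prop}\label{prop:braid}
The functors $\sT_s$ and $\sT'_s$ are mutually inverse, and the $\sT_s$ satisfy the braid relations of $W$. This holds with or without equivariance.
\end{prop}

\begin{proof}
Let $\Psi$ be a composite of these functors for which the corresponding product in $W$ is trivial. Suppose $\Psi\sL(\lambda)\simeq\sL(\lambda)$ equivariantly for all regular dominant $\lambda$. We claim that $\Psi\simeq\id$. Its kernel is a bounded coherent complex on $Y\times Y$, with support proper over the first factor. Apply $\Psi$ to large powers of an ample $\sL(\lambda)$. Serre vanishing shows that the kernel is a sheaf, flat over the first factor, with Hilbert polynomial $1$. It is therefore a line bundle on the graph of a morphism $Y\to Y$. The morphism is generically the identity, so it is the identity. The line bundle is trivial by hypothesis.

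Now let $\lambda_n$ be regular. Objects right orthogonal to $\cD_{n-1}$ are isomorphic as soon as they are isomorphic modulo $\cD_{n-1}$. So Lemmas~\ref{lem:orth} and \ref{lem:congruence} give $\sT_s\sT'_s\nabla_n\simeq\nabla_n$, and hence $\sT_s\sT'_s\simeq\id$. By the isomorphism in \eqref{eq:triangles}, $\sT_s$ then has a left inverse as well. For a reduced word $w=s_1\cdots s_m$, the object $\sT'_{s_1}\cdots\sT'_{s_m}\nabla_n$ is isomorphic to $\sL(w\lambda_n)$ modulo $\cD_{n-1}$. So it depends only on $w$, and the claim gives the braid relations.
\end{proof}

Define $\sT_w$ and $\sT'_w=\sT_{w^{-1}}^{-1}$ using reduced words. For every $n$, Lemma~\ref{lem:congruence} gives
\begin{equation}\label{eq:orbit}
\sT'_w\nabla_n\simeq\sL(w\lambda_n)\quad\text{in }\cD_n/\cD_{n-1}.
\end{equation}

\subsection{Tilting Objects}
In this subsection we forget the equivariance. Then $\mathsf L_\lambda$ depends only on the class of $\lambda$ modulo the characters of $H$. By (A2), the quotient $\mathbb Y$ of $\XX_\theta$ by these characters is the full weight lattice.

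Recall that the braid group of $W\ltimes\mathbb Y$ has generators $\sT_v$ for $v\in W\ltimes\mathbb Y$, with $\sT_v\sT_{v'}=\sT_{vv'}$ when lengths add. By \cite[Theorem 1.1.3]{BR} it is also generated by the braid group of $W$ and a copy $\{\mathsf L_\lambda\}$ of $\mathbb Y$, subject to
\[
\sT_s\mathsf L_\lambda=\mathsf L_\lambda\sT_s\ \text{ if }\langle\lambda,\alpha_s^\vee\rangle=0,\qquad \mathsf L_\lambda=\sT_s\mathsf L_{s\lambda}\sT_s\ \text{ if }\langle\lambda,\alpha_s^\vee\rangle=1.
\]
For dominant $\lambda$, the element $\mathsf L_\lambda$ is the generator attached to translation by $\lambda$. Our functors satisfy the first relation by the projection formula, and the second by \eqref{eq:triangles}. So this group acts, up to isomorphism of functors, on $D^b(\mathrm{Coh}\,Y)$.

For an affine simple reflection $s_0$ we can write $\sT_{s_0}=b\sT_sb^{-1}$ in the braid group, with $s$ a simple reflection of $W$. Indeed, its vertex is either joined to a finite vertex by a simple edge, or moved to one by an element of length zero. For any such expression put $\Xi_{s_0}=b\Xi_sb^{-1}$. This functor is self-adjoint and sits in triangles as in \eqref{eq:triangles}.

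Let $\cT$ be the smallest full subcategory which contains $\sO_Y$ and is stable under finite sums, summands, all the $\Xi_s$ and $\Xi_{s_0}$, and the $\sT_v$ with $v$ of length zero.

\begin{prop}\label{prop:tilting}
\begin{enumerate}
\item For $\sF,\sF'\in\cT$, the complex $\RHom(\sF,\sF')$ is a finite projective $\O[P]$-module in degree zero.
\item There is an equivariant $\sE\in\cT$, having $\sO_Y$ as a summand, which generates $D^b(\mathrm{Coh}\,Y)$ and such that $\cT$ consists of the summands of its powers. The algebra $A=\End(\sE)$ is a perfect $A^e$-module.
\item The functor $\Gamma$ from $\cT$ to $S$-modules is fully faithful, and $\Gamma(\Xi_s\sF)=R\otimes_{R^s}\Gamma(\sF)$.
\item The functor $\varphi^*$ preserves $\cT$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) For any simple reflection $s$, finite or affine, one of the two triangles exhibits $\Xi_s\sT_v$ as an extension of $\sT_v$ and $\sT_{sv}$ in some order. So each object of $\cT$ is a summand of an iterated extension of objects $\sT_v\sO_Y$. The $\sT_s$ with $s\in W$ fix $\sO_Y$, so $\RHom(\sO_Y,\sT_v\sO_Y)$ depends only on $WvW$. This double coset contains a dominant translation, so by Lemma~\ref{lem:vanishing} the complex lies in degrees $\leq0$. By adjunction, so does every $\RHom(\sF,\sF')$. This is a perfect complex over $\O[P]$. Its dual is $\RHom(\sF',\sF)$ by Grothendieck duality, since $Y$ and $P$ have trivial canonical bundles. A perfect complex which lies in degrees $\leq 0$ together with its dual is a projective module.

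(2) The thick subcategory generated by $\cT$ is stable under the braid group, so it contains every $\sL(\lambda)$. Finitely many of these generate $D^b(\mathrm{Coh}\,Y)$. So there is a generator $\sE$ which is a finite sum of $\sO_Y$ and objects obtained from $\sO_Y$ by our functors. These have equivariant lifts. By (1), each $\sF\in\cT$ corresponds to a perfect $A$-module $M$ with $\Ext^{>0}_A(M,A)=0$, which is therefore projective. Finally, under the equivalence given by $\sE\boxtimes\sE^\vee$, the bimodule $A$ corresponds to the structure sheaf of the diagonal in the regular scheme $Y\times_\O Y$.

(3) The source and target of $\Hom(\sF,\sF')\to\Hom_S(\Gamma\sF,\Gamma\sF')$ are reflexive $\O[P]$-modules by (1). The map is an isomorphism where $\pi$ is finite, and this locus contains the points of codimension one because $Y$ is integral. The formula follows from Lemma~\ref{lem:rankone}.

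(4) The subscheme $Y\times_{Y_s}Y\subset Y\times_PY$ is defined by a condition on the two Borel subgroups alone. So Lemma~\ref{lem:local}(2) and flat base change show that $\varphi^*$ intertwines the functors $\Xi_s$, $\sT'_s$ and $\mathsf L_\lambda$ according to the diagram automorphism induced by $\sigma$. The definition of $\cT$ is invariant under diagram automorphisms.
\end{proof}

\section{The Action of Soergel Bimodules}\label{sec:soergel}

A \emph{Bott--Samelson bimodule} is a tensor product over $R$ of bimodules $\Xi_s$. Let $\cH$ be the full monoidal category of $R\otimes_ZR$-modules consisting of summands of finite sums of these. We write the product by juxtaposition. By Fact~\ref{fact:basic}, $\cH$ contains every $\Xi_J$, and a Bott--Samelson bimodule $C$ has a two-sided dual $C^\vee$, given by the reversed word. By Lemma~\ref{lem:local}(1), the formula $F(C)=Z\otimes_{\varphi,Z}C$ defines a monoidal endofunctor of $\cH$.

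By Proposition~\ref{prop:tilting}(3), $\cH$ acts on $\cT$ through $\Gamma(C\sF)=C\otimes_R\Gamma(\sF)$. Base change gives isomorphisms $\varphi^*(C\sF)\simeq F(C)\varphi^*\sF$ compatible with products. The equivariant $A$-bimodules $\Hom(\sE,C\sE)$ are projective on both sides, so $\cH$ acts by exact functors on $A$-modules and on equivariant $A$-modules. Through $\sE$, this gives actions on the enhanced derived categories of sheaves and of equivariant sheaves on $Y$. The bimodule $\Xi_s$ acts by the functor $\Xi_s$, and the formula for $\Gamma(C\sF)$ extends to complexes.

\begin{prop}\label{prop:block}
Let $\nabla=\nabla_n$, and let $W_J$ be the stabilizer of $\lambda_n$. There is a map $\mathrm{ev}:\Xi_J\nabla\to\nabla$ inducing isomorphisms
\[
\Hom_\cH(C,\Xi_J)\simeq\RHom^H(C\nabla,\nabla)\qquad(C\in\cH).
\]
If $r_i$ is a basis of $R=\End^H(\nabla)$ over $R^J$, the maps $\mathrm{ev}\circ\Xi_J(r_i)$ give an isomorphism $\Xi_J\nabla\simeq\nabla^{\oplus|W_J|}$.
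\end{prop}

\begin{proof}
Write $\Gamma(\nabla)=R\otimes_{R^J}M_J$ as in Lemma~\ref{lem:descent}. For $s\in J$ we have $\Xi_s\nabla\simeq\nabla^{\oplus2}$, so $\Xi_J\nabla$ is a summand of a power of $\nabla$. The functor $\Gamma$ is fully faithful on such objects, since $S$ is normal and so $\End_S(\Gamma\nabla)=S$. Define $\mathrm{ev}$ by applying $\partial_J$ to the middle factor of
\[
\Gamma(\Xi_J\nabla)=R\otimes_{R^J}R\otimes_{R^J}M_J.
\]
The last assertion now follows from Fact~\ref{fact:basic}(3). The same fact identifies $\Hom_\cH(C,\Xi_J)$ with $\Hom_{R\otimes R^J}(C,R)$. An element $u$ of the latter is sent to a map $C\nabla\to\nabla$ which induces $u\otimes M_J$ on global sections.

We may take $C$ to be the Bott--Samelson bimodule of a word. By \eqref{eq:triangles}, $C\nabla$ is an iterated extension of objects $\sT'_w\nabla$, one for each subword, with $w$ the product of the subword. By \eqref{eq:orbit} and Lemma~\ref{lem:orth}, $\RHom^H(\sT'_w\nabla,\nabla)$ is $R$ if $w\in W_J$, and zero otherwise. So $\RHom^H(C\nabla,\nabla)$ is a free $R$-module in degree zero, whose rank is the number of subwords with product in $W_J$. Generically $C$ is the sum of the graphs of the products of the subwords, so the torsion-free module $\Hom_{R\otimes R^J}(C,R)$ has the same rank.

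It remains to show that our map is injective modulo each prime element $c$ of the regular local ring $Z$. Suppose $u\otimes M_J$ is divisible by $c$, and let $\mathfrak p\ni c$ be a prime of $R^J$ of height one. The module $(M_J)_{\mathfrak p}$ is torsion-free. Its fiber at $\mathfrak p$ is non-zero, because $\nabla$ is globally generated and $Y\to\Spec R$ is surjective. So it is faithfully flat over the discrete valuation ring $R^J_{\mathfrak p}$, and hence $u(C)\subset cR_{\mathfrak p}$. This holds for all such $\mathfrak p$, so $u(C)\subset cR$.
\end{proof}

Let $\sB$ be the sum of the Bott--Samelson bimodules of all words no longer than a reduced word for $w_0$. Put $A_\cH=\End(\sB)$.

\begin{cor}\label{cor:smooth}
The category $\cH$ consists of the summands of powers of $\sB$. The algebra $A_\cH$ is finite free over $Z$, has finite global dimension, and is a perfect $A_\cH^e$-module.
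\end{cor}

\begin{proof}
Take $\lambda_n$ regular. By Proposition~\ref{prop:block} and adjunction, $\Hom_\cH(C,C')=\RHom^H(C\nabla,C'\nabla)$, and this module is free over $Z$. The object $\sB\nabla$ generates the same thick subcategory as the $\sT'_w\nabla$, and this subcategory contains every $C\nabla$. So it is the category of perfect $A_\cH$-complexes, and the first claim follows as in Proposition~\ref{prop:tilting}(2).

The generators $\sT'_w\nabla$ have derived endomorphism ring $R$. Moreover
\[
\RHom^H(\sT'_v\nabla,\sT'_w\nabla)=\RHom^H(\sT_{w^{-1}}\sT'_v\nabla,\nabla)
\]
vanishes unless $v\leq w$, because the first argument on the right is built from shifts of $\sT'_{uv}\nabla$ with $u\leq w^{-1}$. So the generators are semiorthogonal. Their external products with their duals are semiorthogonal generators for $A_\cH^e$, with endomorphism ring $R\otimes_\O R$. Both $R$ and $R\otimes_\O R$ are regular. Each semiorthogonal component of a finitely generated module over $A_\cH$ or $A^e_\cH$ is given by a bounded coherent complex over one of these rings. So every such module is perfect. The global dimension of $A_\cH$ is finite because it is finite over the local ring $Z$.
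\end{proof}

We now pass to stable $\infty$-categories. Let $\bH=\Ind K^b(\cH)=D(A_\cH)$. It is a rigid monoidal category: it is compactly generated, and its compact objects are the dualizable ones. It acts on $\bM=D_{\mathrm{qc}}(Y)=D(A)$ and on $\Ind\cD$. For a compact object $m$ of a module category, let $\iHom(m,-)$ be the right adjoint of $C\mapsto Cm$. By rigidity, any colimit-preserving right adjoint of an $\bH$-linear functor is $\bH$-linear. This applies to $\iHom(m,-)$, and to the right adjoint projection $p_n$ of $\Ind\cD$ onto $\Ind\cD_n$.

\begin{cor}\label{cor:graded}
The identity functor of $\Ind\cD$ is the colimit of the $p_n$. Let $\Delta_n=\sT_{w_0}\sL(w_0\lambda_n)$. As an $\bH$-linear functor, $\mathrm{gr}_n=\cone(p_{n-1}\to p_n)$ is a summand of $\iHom(\Delta_n,-)\nabla_n$.
\end{cor}

\begin{proof}
The first claim may be checked on $\cD$, where it is clear. The functor $\mathrm{gr}_n$ takes values in the right orthogonal of $\cD_{n-1}$ in $\Ind\cD_n$. By \eqref{eq:orbit}, this category is generated over $\bH$ by $\nabla_n$. Composing the counit with the endomorphisms $r_i$ of $\nabla_n$ gives an $\bH$-linear transformation
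\[
\iHom(\nabla_n,-)\nabla_n\to\id^{\oplus|W_J|}.
\]
Proposition~\ref{prop:block} says that it is an isomorphism on $\nabla_n$. So it is an isomorphism on the whole category, and $\mathrm{gr}_n^{\oplus|W_J|}\simeq\iHom(\nabla_n,\mathrm{gr}_n(-))\nabla_n$.

The object $\Delta_n\in\cD_n$ is left orthogonal to $\cD_{n-1}$, and it is isomorphic to $\nabla_n$ modulo $\cD_{n-1}$ by \eqref{eq:orbit}. So there is a map $\Delta_n\to\nabla_n$ with cone in $\cD_{n-1}$. Therefore
\[
\iHom(\nabla_n,\mathrm{gr}_n(-))\simeq\iHom(\Delta_n,\mathrm{gr}_n(-))\simeq\iHom(\Delta_n,p_n(-))\simeq\iHom(\Delta_n,-).\qedhere
\]
\end{proof}

\section{Traces of Frobenius}\label{sec:traces}

\subsection{A Lemma on Hochschild Homology}
The following lemma will give both the self-duality of $\Lambda$ and the depth of $\Pi$.

\begin{lem}\label{lem:hh}
Let $i,j:Z_0\to Z_1$ be maps of flat commutative Noetherian $\O$-algebras, with $i$ flat. Suppose that $E_1=Z_1\otimes^{\mathbf L}_{Z_0\otimes Z_0}Z_0$ lies in degree zero. Let $A_0$ be a finite projective $Z_0$-algebra which is perfect over $A_0^e$. Let $N$ be a finite projective right $A_0\otimes_{Z_0,i}Z_1$-module, with a commuting left action of $A_0$ in which $Z_0$ acts through $j$. Put $\overline A=A_0\otimes_{Z_0}E_1$ and $N^\vee=\Hom_{\overline A}(N\otimes_{Z_1}E_1,\overline A)$.
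\begin{enumerate}
\item We have $\HH_{>0}(A_0,N)=0$, and there is an exact sequence $0\to\HH_0(A_0,N)\to U^0\to U^1\to\cdots$ with each $U^n$ finite projective over $E_1$.
\item The pairing $(n,\xi)\mapsto\tr_{E_1}\big(b\mapsto\xi(bn)\mid\overline A\,\big)$ induces an isomorphism
\[
\HH_0(A_0,N)\simeq\Hom_{E_1}(\HH_0(A_0,N^\vee),E_1).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $V_n=A_0^{\otimes(n+2)}$ be the bar resolution, with tensor products taken over $Z_0$. It is split as a complex of left modules. Taking left module homomorphisms into $A_0$ gives an exact complex of bimodules $0\to A_0\to J^0\to J^1\to\cdots$. Here $J^n=A_0^*\otimes_{Z_0}(A_0^{\otimes n})^*\otimes_{Z_0}A_0$, where $*$ is the $Z_0$-dual and $A_0$ acts on the outer factors. So
\[
N\otimes^{\mathbf L}_{A_0^e}J^n=\big(N\otimes_{A_0}A_0^*\otimes_{Z_0}(A_0^{\otimes n})^*\big)\otimes^{\mathbf L}_{Z_0\otimes Z_0}Z_0.
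\]
The module in parentheses is finite projective over $Z_1$. Hence the result is a finite projective $E_1$-module $U^n$ in degree zero.

For any bimodule $V$ we have $N\otimes^{\mathbf L}_{A_0^e}V=A_0\otimes^{\mathbf L}_{A_0^e}(N\otimes_{A_0}V)$, so $N$ has finite flat dimension over $A_0^e$. Let $C^n$ be the kernel of $J^n\to J^{n+1}$, so that $C^0=A_0$. For $m>0$ we have $\Tor_m(N,C^n)\simeq\Tor_{m+1}(N,C^{n+1})$, and so all these groups vanish. This proves (1).

For a $Z_0$-central bimodule $V$ there is a pairing, natural in $V$,
\[
\big(N\otimes_{A_0^e}\Hom_{A_0}(V,A_0)\big)\times\big(N^\vee\otimes_{A_0^e}V\big)\to E_1,\qquad(n\otimes u,\xi\otimes v)\mapsto\tr\big(b\mapsto\xi(u(vb)n)\big).
\]
It is well defined by cyclicity of the trace. For $V=V_0$ it is the evaluation pairing between $(N\otimes_{Z_1}E_1)\otimes_{A_0}A_0^*$ and $N^\vee$, which is perfect because $N$ is projective. It is therefore perfect for each $V_n$. So $U^0\to U^1$ is dual to the Hochschild boundary with cokernel $\HH_0(A_0,N^\vee)$. Taking its kernel proves (2).
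\end{proof}

\subsection{A Self-Injective Order}
We recall the formalism of categorical traces; see \cite[\S\S3--4]{GKRV} and, over general coefficient rings, \cite[\S7]{Zh2}. All categories and functors are $\O$-linear, and functors preserve colimits. The trace $\tr(\Psi)$ of an endofunctor of $D(A_0)$ is the Hochschild homology of the corresponding bimodule.

\begin{fact}\label{fact:trace}
For a bimodule category $\mathbf Q$ over the rigid category $\bH$, the canonical functor $\mathbf Q\to\bH\otimes_{\bH\otimes\bH^{\mathrm{rev}}}\mathbf Q$ has a conservative, colimit-preserving right adjoint. This adjoint commutes with bimodule functors. The resulting monad sends $m$ to the derived coend $\int^CCmC^\vee$ over compact $C$, and its multiplication is induced by the product of $\bH$.
\end{fact}

Take $\mathbf Q=\bH$, with the left action twisted by $F$, and call the canonical functor $I:\bH\to\mathrm{Tr}$. Then $I\sB$ is a compact generator of $\mathrm{Tr}$. Its derived endomorphism algebra is the trace of the functor $\Theta(C)=\sB^\vee F(C)\sB$ on $\bH$. In degree zero this is the algebra
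\[
\Lambda=\int^{C\in\cH}\Hom_\cH(\sB C,F(C)\sB).
\]
The product $g\circ f$ of $f:\sB C\to F(C)\sB$ and $g:\sB C'\to F(C')\sB$ is the composite
\[
\sB CC'\to F(C)\sB C'\to F(CC')\sB.
\]
The action of $Z$ on $\sB$ makes $\Lambda$ an $E$-algebra.

\begin{prop}\label{prop:order}
We have $\mathrm{Tr}\simeq D(\Lambda)$. The algebra $\Lambda$ is finite free over $\O$, and $\Lambda\simeq\Hom_\O(\Lambda,\O)$ as a left module and as a right module.
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem:hh} with $Z_0=Z_1=Z$, $(i,j)=(\id,\varphi)$, $A_0=A_\cH$ and $N=\Hom(\sB,\Theta\sB)$. Its hypotheses hold by Lemma~\ref{lem:local}(3) and Corollary~\ref{cor:smooth}. Part (1) shows that the derived endomorphism algebra of $I\sB$ is $\Lambda$, and that it is finite free over $\O$.

Part (2) identifies $\int^C\Hom(C,\Theta C)$ with the $E$-dual of $\int^{C'}\Hom(\Theta C',C')$. It pairs $n:C\to\Theta C$ and $\xi:\Theta C'\to C'$ to the trace of
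\[
b\mapsto\xi\circ\Theta(b)\circ n\quad\text{on }\Hom(C,C')\otimes_ZE.
\]
We may take $C$ and $C'$ to be sums of Bott--Samelson bimodules. By adjunction, $n$ corresponds to a map $f:\sB C\to F(C)\sB$, and $\xi$ to a map $g:\sB C'^\vee\to F(C'^\vee)\sB$. Thus both coends are $\Lambda$. Put $C''=CC'^\vee$. Then $b$ corresponds to a map $h:C''\to R$, and the operator above sends $h$ to
\[
C''\to\sB^\vee\sB C''\xrightarrow{\,g\circ f\,}\sB^\vee F(C'')\sB\xrightarrow{\,F(h)\,}\sB^\vee\sB\to R,
\]
where the outer maps are the unit and counit. This depends only on $g\circ f$. So the pairing has the form $t(g\circ f)$, where $t:\Lambda\to E$ is the pairing with the identity.

As $E$ is a local complete intersection which is finite flat over $\O$, there is a linear form $E\to\O$ generating $\Hom_\O(E,\O)$. Composing with it, we get a linear form $t'$ on $\Lambda$ for which $t'(g\circ f)$ is a perfect pairing over $\O$.
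\end{proof}

\subsection{A Cohen--Macaulay Module}
A \emph{twisted functor} is an $\bH$-linear functor $\Psi$ from $\bM$ to the module ${}_F\bM$ with action twisted by $F$. These form the category $\bM^\vee\otimes_\bH{}_F\bM$. This is the tensor product of Fact~\ref{fact:trace} for $\mathbf Q={}_F\bM\otimes\bM^\vee$, and the right adjoint forgets the $\bH$-linearity. The bimodule functor $\iHom$ therefore induces a functor $\Psi\mapsto[\Psi]\in\mathrm{Tr}$. By construction and by Fact~\ref{fact:trace}, for compact $m\in\bM$ we have
\begin{equation}\label{eq:class}
[F(\iHom(m,-))m']=I(\iHom(m,m')),\qquad\RHom(I\sB,[\Psi])=\tr(\sB^\vee\Psi).
\end{equation}
The second identity is natural in $\sB$ and $\Psi$.

By Lemma~\ref{lem:local}(2), the base change of $a:H\times P\to P$ to $Y$ is a map $a:H\times Y\to Y$. Define
\[
\Phi=\mathrm{pr}_{Y*}a^*,\qquad\text{so that}\qquad\Gamma(\Phi\sF)=\O[H\times P]\otimes_{a,\O[P]}\Gamma(\sF)\quad(\sF\in\cT).
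\]
As $\sE$ is equivariant, $\Phi\sE\simeq\O[H]\otimes_\O\varphi^*\sE$. So $\Phi$ sends $\cT$ to summands of sums of objects of $\cT$, and these form an ordinary category. The displayed formula thus makes $\Phi$ a twisted functor, on which $\O[H\times P]$ acts by endomorphisms. Put $\Pi=\RHom(I\sB,[\Phi])\in D(\Lambda)$.

\begin{prop}\label{prop:mcm}
The complex $\Pi$ is a $\Lambda$-module in degree zero. It has a commuting action of $\O[X]$, and the two actions of $E$ agree. As an $\O[X]$-module it is finitely generated and maximal Cohen--Macaulay, and has $\O[X]$ as a summand.
\end{prop}

\begin{proof}
For $C\in\cH$ we have $\tr(C\Phi)=\HH_*(A,N_C)$, where
\[
N_C=\Hom(\sE,C\Phi\sE)=\O[H]\otimes_\O\Hom(\sE,C\varphi^*\sE).
\]
By Proposition~\ref{prop:tilting} and Lemma~\ref{lem:local}(3), we may apply Lemma~\ref{lem:hh} with $Z_0=\O[P]$, $Z_1=\O[H\times P]$, $(i,j)=(\mathrm{pr}_P^*,a^*)$ and $E_1=\O[X]$. So $\tr(C\Phi)$ is a finite $\O[X]$-module in degree zero, and an $n$th syzygy for every $n$. As $X$ is Cohen--Macaulay, it is maximal Cohen--Macaulay. This applies to $\Pi=\tr(\sB^\vee\Phi)$. Both actions of $E$ come from multiplication by $Z\subset\O[P]$ on $\sB^\vee\Phi\sE$.

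Since $\Xi_W$ is a summand of $\sB^\vee$, it remains to compute $\tr(\Xi_W\Phi)$. Put $M=\Hom(\sO_Y,\sE)$ and $M'=\Hom(\sE,\sO_Y)$. By Lemma~\ref{lem:descent} we have $\Gamma(\Xi_W\sF)=S\otimes_{\O[P]}\Gamma(\sF)$, so
\[
N_{\Xi_W}=M'\otimes_{\O[P]}\O[H\times P]\otimes_{a,\O[P]}M.
\]
As $\sO_Y$ is a summand of $\sE$, we have $M'\otimes_AM=S$. Hence $\HH_0(A,N_{\Xi_W})=S\otimes_{\O[P]}\O[X]$, which is free of rank $|W|$.
\end{proof}

\begin{prop}\label{prop:flat}
The module $\Pi$ has finite flat dimension over $\Lambda$.
\end{prop}

\begin{proof}
Let $f^*:\Ind\cD\to\bM$ forget the equivariance, and let $f_*$ be its right adjoint. The functor $f^*$ factors through equivariant quasi-coherent complexes. This gives an $\bH$-linear map from $f^*f_*$ to the averaging functor, which pulls back along the action $H\times Y\to Y$ and pushes forward along the projection.

We claim this map is an isomorphism. Write $\O[H]$ as a union of subrepresentations $V$ of finite rank. Each $V$ is filtered by characters as a $B$-module, so $m\otimes V\in\cD$ for $m\in\cD$. For $m'\in\cD$ we have
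\[
\operatorname{colim}_V\RHom^H(m',m\otimes V)=\RHom^H(m',m\otimes\O[H])=\RHom(m',m).
\]
Thus $f_*f^*m=\operatorname{colim}_Vm\otimes V$. This proves the claim on the objects $f^*m$, which generate $\bM$. Therefore $\Phi\simeq\varphi^*f^*f_*$ as twisted functors.

By Corollary~\ref{cor:graded}, $\Phi$ is the colimit of the twisted functors $\varphi^*f^*p_nf_*$, and the $n$th graded piece is a summand of
\[
F(\iHom(f^*\Delta_n,-))\,\varphi^*f^*\nabla_n.
\]
By \eqref{eq:class}, $\Pi$ is then a colimit of iterated extensions of summands of the complexes $K_n\otimes^{\mathbf L}_{A_\cH}\Lambda$, where
\[
K_n=\RHom\big(\sB\,\sT_{w_0}\sL(w_0\lambda_n),\ \varphi^*\sL(\lambda_n)\big)\in D(A_\cH).
\]
The functor $\sB\,\sT_{w_0}$ has a bounded coherent kernel which does not depend on $n$, and $Y$ is regular of finite dimension. So the cohomology of $K_n$ lies in a range of degrees independent of $n$. Since $A_\cH$ has finite global dimension, the $K_n$ have Tor-amplitude in a fixed interval. This property is preserved by base change to $\Lambda$, and by summands, extensions and filtered colimits.
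\end{proof}

\section{Fixed Inertial Types: Tame Case}\label{sec:tame}

Let $\mathcal R$ be the completed local ring of $X$ at $x$, and let $\varpi,t_1,\dots,t_d$ be a system of parameters of $\sO_{X,x}$. We abbreviate $t_1,\dots,t_d$ to $t$.

\begin{thm}\label{thm:constant}
There is an $E$-module $\Pi_0$, finite free over $\O$, such that $\mathcal R$ is a summand of $\Pi_0[[t]]$ as an $E[[t]]$-module.
\end{thm}

\begin{proof}
The localization $\Pi_x$ is a filtered colimit of copies of $\Pi$, so it has finite flat dimension over $\Lambda$ by Proposition~\ref{prop:flat}. By Proposition~\ref{prop:mcm}, the sequence $t,\varpi$ is regular on $\Pi_x$. So $\Pi_0=\Pi_x/(t)$ is finite free over $\O$, and the Koszul complex shows that it has finite projective dimension over $\Lambda$. On the other hand, Proposition~\ref{prop:order} gives
\[
\Ext^i_\Lambda(\Pi_0,\Lambda)=\Ext^i_\O(\Pi_0,\O)=0\qquad(i>0).
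\]
Hence $\Pi_0$ is a projective $\Lambda$-module.

Choose a $\Lambda$-linear section of $\widehat\Pi_x\to\Pi_0$. It extends to a map $\Pi_0[[t]]\to\widehat\Pi_x$ of finite free $\O[[t]]$-modules. This is an isomorphism modulo $(t)$, hence an isomorphism. It is $E[[t]]$-linear, and $\mathcal R$ is a summand of $\widehat\Pi_x$ by Proposition~\ref{prop:mcm}.
\end{proof}

\begin{cor}\label{cor:tame}
For every idempotent $e\in E[1/p]$, the ring $e\mathcal R$ is zero or Cohen--Macaulay. If $e_1,\dots,e_n$ are $n\geq2$ orthogonal idempotents with $e_i\mathcal R\neq0$, then $e_1\mathcal R\otimes_{\mathcal R}\dots\otimes_{\mathcal R}e_n\mathcal R$ is Cohen--Macaulay of dimension $\dim\mathcal R-1$.
\end{cor}

\begin{proof}
The $\O[[t]]$-module $e\mathcal R$ is a summand of $(e\Pi_0)[[t]]$, so it is free. The second ring is $\mathcal R/\sum\ker e_i$, and it is non-zero because $\mathcal R$ is local. It is a summand of $M[[t]]$, where $M=\Pi_0/\sum\ker e_i$ has finite length. So $t$ is a regular system of parameters for it.
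\end{proof}

\section{Fixed Inertial Types in General}\label{sec:general}

We return to $\rhobar:\Gamma_L\to G(k)$, and reduce to the tame case along the lines of \cite{CHT,DHKM}. Let $I'$ be the kernel of a surjection $I_L\to\mathbf Z_p$. Its pro-order is prime to $p$. By \cite[Lemma 2.4.10]{CHT} we have $\Gamma_L=I'\rtimes T_q$, where $T_q=\widehat{\mathbf Z}\ltimes\mathbf Z_p$ has generators $\phi$ and $\tau$ with $\phi\tau\phi^{-1}=\tau^q$. The identity component of the centralizer of $\rhobar(I')$ in $G_{\overline k}$ is reductive \cite[A.8.12]{CGP}, and $\rhobar(\tau)$ acts on its Dynkin diagram. We assume:
\begin{enumerate}
\item[$(*)$] no power of $\rhobar(\tau)$ sends a vertex of this diagram to an adjacent vertex.
\end{enumerate}
This can fail only if a power of $\rhobar(\tau)$ reverses a component of type $A_{2n}$. As $\rhobar(\tau)$ has $p$-power order, $(*)$ holds whenever $p$ is odd. It also holds if $G$ is connected and $\rhobar$ is tame. In that case $\rhobar(I')$ is generated by one semisimple element, and unipotent elements of its centralizer lie in the identity component.

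\begin{prop}\label{prop:reduction}
Assume $(*)$. After enlarging $\O$, there is a tame datum satisfying (A1) and (A2), and a flat local map from $R^\square$ to a power series ring $\widetilde{\mathcal R}$ over $\mathcal R$, with the following property. The inertial type of the lift given by a $\overline K$-point of $\widetilde{\mathcal R}$ depends only on the induced point of $\Spec E$.
\end{prop}

\begin{proof}
Since $I'$ has no higher cohomology with coefficients in $\operatorname{Lie}G_k$, the restriction $\rhobar|_{I'}$ has a lift $r:I'\to G(\O)$ with finite image. For the same reason, two lifts which agree modulo a nilpotent ideal are conjugate by an element which is trivial modulo that ideal. Hence the centralizer of $r$ is smooth, and its identity component $H$ is a reductive group scheme \cite[Proposition 3.1.3]{Con}. Also, each $\rhobar(\gamma)$ lifts to an element $\widetilde\gamma\in G(\O)$ which conjugates $r$ to $r(\gamma\,\cdot\,\gamma^{-1})$. Such an element normalizes $H$.

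After enlarging $\O$, pin $H$, and choose $\theta_0\in H(\O)\widetilde\tau$ and $\delta\in H(\O)\widetilde\phi$ preserving the pinning. Let $\theta$ and $\sigma$ be the automorphisms of $H$ given by conjugation by $\theta_0$ and $\delta^{-1}$. Their orders divide those of $\rhobar(\tau)$ and $\rhobar(\phi)$. The element $z=\delta^{-1}\theta_0^q\delta\theta_0^{-1}$ centralizes $r$ and reduces into $H(k)$, so it lies in $H(\O)$. It preserves the pinning, so it is central. A lift of $\rhobar$ extending $r$ is given by $\phi\mapsto\delta g$ and $\tau\mapsto h\theta_0$ with $g,h\in H$. The relation in $T_q$ says exactly that $(g,h\theta)\in X$, and continuity is automatic over Artinian rings. So $\rhobar$ defines a tame datum, and the completion $\widehat X_x$ classifies the lifts extending $r$. Assumption (A1) is $(*)$.

Let $\widehat G$ be the completion of $G$ at the identity of $G(k)$. By the conjugacy statement above, the conjugation map $\widehat G\times\widehat X_x\to\operatorname{Spf}R^\square$ is formally smooth, hence flat. The type of a lift extending $r$ is determined by the $H$-class of the semisimple part of $h\theta_0$.

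It remains to arrange (A2). Let $H_{\mathrm{sc}}$ be the simply connected cover of the derived group, with maximal torus $T_{\mathrm{sc}}$ and center $\mu$. Embedding $\mu$ antidiagonally, put
\[
H'=H\times_{H_{\mathrm{ad}}}\big((H_{\mathrm{sc}}\times T_{\mathrm{sc}})/\mu\big).
\]
This is a central extension of $H$ by $T_{\mathrm{sc}}$, to which $\theta$ and $\sigma$ lift canonically. The characters $(\omega,\omega)$, for $\omega$ a fundamental weight of $H_{\mathrm{sc}}$, verify (A2). Lift $z$ to $H'(\O)$, and let $X'$ be the resulting scheme of parameters. Locally on $X$, lifting $(g,y)$ to $X'$ amounts to choosing a point in a fiber of the homomorphism
\[
T_{\mathrm{sc}}^2\to T_{\mathrm{sc}},\qquad(u,v)\mapsto u\,\theta(u)^{-1}\,v\,\sigma\big(v\theta(v)\cdots\theta^{q-1}(v)\big)^{-1}.
\]
This is faithfully flat, because $1-q\sigma$ is an isogeny of the torus of $\theta$-coinvariants. So $X'\to X$ is faithfully flat. After enlarging $k$, a point of $X'$ above $x$ gives the required datum and the flat map.

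Finally, in characteristic zero the unipotent parts of $h\theta_0$, of $h\theta$, and of a lift to $H'\theta$ lie in the derived groups of $H$ and $H'$. They are determined by their adjoint actions, so they correspond to each other. The claim about types now follows from Fact~\ref{fact:basic}(2) applied to $H'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $R^\square\to\widetilde{\mathcal R}$ as in Proposition~\ref{prop:reduction}. It is faithfully flat, so $R^\square$ is $\O$-flat and has dimension $\dim G_k+1$. Enlarge $K$ so that all points of $\Spec E[1/p]$ are rational. Let $e\in E[1/p]$ be the idempotent supported on the images of the points of type in $\Sigma$. Then $e$ and $e_\Sigma$ agree at every closed point of $\Spec\widetilde{\mathcal R}[1/p]$, so they are equal there. By flatness,
\[
R^\Sigma\otimes_{R^\square}\widetilde{\mathcal R}=e\widetilde{\mathcal R},
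\]
which is a power series ring over $e\mathcal R$. Distinct types give orthogonal idempotents. The Cohen--Macaulay property descends along flat local maps, and base change to $\widetilde{\mathcal R}$ raises the dimension of every non-zero quotient of $R^\square$ by the same amount. So both parts follow from Corollary~\ref{cor:tame}. The ring in (2) is killed by a power of $\varpi$, so its spectrum is a non-empty union of irreducible components of $\Spec R^\square/\varpi$.
\end{proof}

\begin{remark}\label{rmk:multiplier}
Let $G$ be connected with derived group $G'$, and fix a lift $\nu:\Gamma_L\to(G/G')(\O)$ of the character induced by $\rhobar$. After enlarging $\O$ and twisting by an unramified central character, $\nu$ has finite image. The lifts of $\rhobar$ with similitude character $\nu$ are then all the lifts for the fiber product over $G/G'$ of $G$ with the constant group $\nu(\Gamma_L)$. So Theorem~\ref{thm:main} applies to them, with $\dim G'_k$ in place of $\dim G_k$.
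\end{remark}

\end{document}
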